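\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bM}{\mathbb M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bk}{\bar\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\lt}{\lessapprox}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\crr}{cr}
\DeclareMathOperator{\re}{Re}
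\DeclareMathOperator{\im}{Im}

\title[Anderson's tower of states]{Correlation inequality approach to Anderson's tower of states for quantum rotors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that on the scale of the inverse volume, the spectrum of an ordered array of quantum rotors in dimension $d\ge3$ is asymptotically that of a single rigid rotor. There is exactly one level for each charge, and it is quadratic in the charge. This holds throughout the ordered phase, outside a set of couplings whose measure decays as a power of the size, and it extends to inhomogeneous arrays. The theorems of Koma and Tasaki give variational upper bounds for such levels; we determine the limit spectrum by means of correlation inequalities.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In finite volume the ground state of a quantum antiferromagnet or superfluid is usually unique, hence symmetric, even when it has long-range order. Anderson \cite{An52} explained how a continuous symmetry can nevertheless be broken. The direction of the order parameter should move like a rigid rotor with moment of inertia proportional to the volume $V$. The levels of this rotor, the \emph{tower of states}, should make up the whole spectrum at energies of order $1/V$. This prediction underlies finite-size scaling for magnets and for QCD (see e.g.\ \cite{FP85,Le87,NZ89,HN93}), and it is a standard numerical test for order \cite{BLP92,WSL17}. Our purpose is to derive it from a microscopic Hamiltonian with short-range interactions.

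Quantum rotors, which describe arrays of Josephson junctions, are the basic lattice model for a broken $U(1)$ symmetry. Let $\Lambda=(\Z/L\Z)^d$, $V=L^d$, $\T=\mathbb R/2\pi\Z$, and consider on $L_2(\T^\Lambda)$
\begin{equation}\label{nn}
H=-\frac1{2\beta}\sum_x\frac{\partial^2}{\partial\theta_x^2}-\beta\sum_{x\sim y}\cos(\theta_x-\theta_y).
\end{equation}
Any positive values of the charging and Josephson energies give a multiple of such an operator. The charge $Q=-i\sum_x\partial/\partial\theta_x$ commutes with $H$. Let $\Psi>0$ be the normalized ground state and $E_0$ its energy, and put
\[
A=V(H-E_0),\qquad m=\frac1V\sum_xe^{i\theta_x},\qquad \mu=\|m\Psi\|.
\]
The ordered phase is the half line $\beta>\beta_*$, where $\beta_*$ is the infimum of those $\beta$ for which $\mu$ stays away from zero as $L\to\infty$ through even values. Reflection positivity shows that it is not empty.

\begin{theorem}[Wojtkiewicz--Pusz--Stachura \cite{WPS16}]\label{wps}
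If $d\ge2$, then $\beta_*<\infty$.
\end{theorem}

The rigorous theory of the tower has so far been mainly variational. Horsch and von der Linden \cite{HL88} deduced from long-range order the existence of one excited state with energy $O(1/V)$. Koma and Tasaki \cite{KT94} and Tasaki \cite{Ta19} obtained, for quantum spins and lattice bosons, a state of energy $O(M^2/V)$ and charge $M$. For hard-core bosons a lower bound of the same order appears in \cite{ALSSY}. The spectrum itself is known for infinite-range models \cite{LM62} and for one particle in a Mexican hat potential \cite{MH26}. We know of no proof in the literature, for a short-range lattice Hamiltonian, of either the quadratic law or the absence of further levels.

To state the prediction precisely, let $\la_M$ be the lowest eigenvalue of $A$ on the subspace $Q=M$ and $\Psi_M$ a corresponding unit eigenvector. In the ordered phase $\la_1$ is bounded above and away from zero; see \eqref{charge}.

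\begin{defn}\label{rigid}
A sequence of systems with $L\to\infty$ is \emph{asymptotically a rigid rotor} if, for suitable phases of the $\Psi_M$, every $M\in\Z$ and every $\tau>0$,
\begin{enumerate}
\item[I)] $\la_M-M^2\la_1\to0$;
\item[II)] $\Tr e^{-\tau A}-\sum_{k\in\Z}e^{-\tau\la_1k^2}\to0$;
\item[III)] $\|m\Psi_M-\mu\Psi_{M+1}\|\to0$ and $\|\bar m\Psi_M-\mu\Psi_{M-1}\|\to0$.
\end{enumerate}
\end{defn}

Given I), condition II) says that all other eigenvalues of $A$ tend to infinity. Condition III) identifies $m/\mu$ with the position of the rotor. In particular the trial states $m^M\Psi$ of Koma and Tasaki become exact.

\begin{theorem}\label{main}
Let $d\ge3$, $\beta_*<\beta_0<\beta_1$ and $0<\alpha<(d-2)/2$. There are sets $B_L\subset[\beta_0,\beta_1]$ of Lebesgue measure at most $L^{-\alpha}$ such that \eqref{nn} is asymptotically a rigid rotor along every sequence $(L,\beta_L)$ with $L$ even, $L\to\infty$ and $\beta_L\in[\beta_0,\beta_1]\setminus B_L$.
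\end{theorem}

The series $\sum_k|B_{2^k}|$ and $\sum_L|B_L|/L$ converge. Hence for almost every fixed $\beta>\beta_*$ the conclusion holds along $L=2^k$, and also along all even $L$ outside a set of density zero. If $d\ge5$ we may take $\alpha>1$, and then no sizes need to be omitted.

The proof is not perturbative, and it needs neither reflection positivity nor translation invariance. We shall in fact treat
\begin{equation}\label{gen}
H=-\frac1{2\beta}\sum_x\frac1{I_x}\frac{\partial^2}{\partial\theta_x^2}-\beta\sum_{\{x,y\}}J_{xy}\cos(\theta_x-\theta_y).
\end{equation}
The coefficients may depend arbitrarily on $L$, provided that for a fixed $R$
\begin{equation}\label{coef}
1\le I_x\le R,\qquad J_{xy}\ge0,\qquad J_{xy}\ge1\ \text{ if }x\sim y,\qquad\sum_yJ_{xy}\le R.
\end{equation}

\begin{theorem}\label{main2}
Let $d\ge3$, $0<\beta_0<\beta_1$ and $0<\alpha<(d-2)/2$. Assume \eqref{coef}. Suppose that for some $q>0$ and all $L$ in an infinite set, the ground state of \eqref{gen} at $\beta=\beta_0$ satisfies
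\begin{equation}\label{lro}
\av{\Psi,\cos(\theta_x-\theta_y)\Psi}\ge q\qquad(x,y\in\Lambda).
\end{equation}
Then there are sets $B_L$ of measure at most $L^{-\alpha}$ such that \eqref{gen} is asymptotically a rigid rotor along every sequence of these sizes with $\beta_L\in[\beta_0,\beta_1]\setminus B_L$.
\end{theorem}

By Lemma \ref{cayley}, hypothesis \eqref{lro} holds for all coefficients \eqref{coef} as soon as $\beta_0>\beta_*$ and $L$ is even. Disordered arrays are therefore included. We do not cover $d=2$, and we do not know whether the sets $B_L$ are needed.

Let us describe the argument. In the path integral on a time interval of length comparable to $V$, we must show that the direction of $m$ at one instant separates the past from the future. We cut time into windows of length $L$ and couple all spins of a window weakly to one additional rotor, its \emph{ghost}, with total strength $\kappa$. If $\kappa\gg\sqrt V$, a random walk expansion shows that the ghost separates past and future. If $\kappa\ll V/L$, the ghosts have less effect than a small increase of $\beta$, and for most $\beta$ this is negligible. The two ranges overlap when $d\ge3$.

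Our tools are the inequalities of \cite{Gi70,Du76,KPV76} and the expansion of \cite{BFS82}. Propagating information from neighbouring to distant pairs of spins is an idea of Lebowitz \cite{Leb77}, adapted to rotors in \cite{MMP78}; Proposition \ref{chain} is a quantitative version. Trading a perturbation for an increase of $\beta$ by a differential inequality follows Aizenman and Grimmett \cite{AG91}. To take the limit we combine an ultraproduct with a uniform tail estimate from the gradient form, as is done for matrix approximations of noncommutative tori in \cite{JRZ18}.

Section \ref{s2} introduces the path measures and their correlation inequalities, and Section \ref{s3} contains estimates valid at every coupling in the ordered phase. The two ranges of $\kappa$ are studied in Sections \ref{s4} and \ref{s5}. We prove Theorems \ref{main} and \ref{main2} in Section \ref{s6}, and in Section \ref{s7} we deduce the spectrum in a small external field.

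\section{Ferromagnetic rotors on graphs and on paths}\label{s2}

A \emph{ferromagnet} is a probability measure $Z^{-1}\exp(\sum J_{uv}\cos(\theta_u-\theta_v))\,d\theta$ on finitely many angles, with $J_{uv}\ge0$. We write $S_u=(S^1_u,S^2_u)=(\cos\theta_u,\sin\theta_u)$. An integer combination $a$ of the angles is called a \emph{form}, and $f(a)=\av{\cos a}$. We use two classical facts.

\begin{enumerate}
\item[(G)] (Ginibre \cite{Gi70}) Every product of factors $\cos a(\theta)\pm\cos a(\theta')$ has nonnegative integral. Consequently $f(a)\ge0$ and $\Cov(\cos a,\cos b)\ge0$. Thus $f(a)$ increases when couplings are increased or vertices are identified.
\item[(T)] (\cite{Du76,KPV76}) If external fields with nonnegative components are added, then $\Cov(S^i_u,S^i_v)\ge0$ for $i=1,2$, and $\Cov(S^1_u,S^2_v)\le0$. This holds in any orthonormal frame of the plane.
\end{enumerate}

The second inequality of the next lemma is the rotor analogue of an inequality of \cite{RS17}. The doubling argument is also used in \cite{DHY26}.

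\begin{lemma}\label{super}
We have $f(\theta_u-\theta_v)\ge f(\theta_u-\theta_w)f(\theta_w-\theta_v)$ and $f(a+b)\ge f(a)^2f(b)^2$.
\end{lemma}
\begin{proof}
Fix $\theta_w=0$. By (T), $\av{S^1_uS^1_v}+\av{S^2_uS^2_v}\ge\av{S^1_u}\av{S^1_v}$, which is the first claim. Next apply (G) to two independent copies and the forms $a(\theta)+a(\theta')$ and $b(\theta)-b(\theta')$. This gives $f(a+b)f(a-b)\ge f(a)^2f(b)^2$.
\end{proof}

Let $B$ be a convex combination of cosines of forms and put $\Delta(a)=\Cov(B,\cos a)\in[0,1]$.

\begin{lemma}\label{cs}
For all forms $a,b$,
\[
|f(b)\Delta(a)-f(a)\Delta(b)|\le\big(\Delta(a+b)\Delta(a-b)\big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Write two independent copies as $\theta=\xi+\zeta$ and $\theta'=\xi-\zeta$, and let $\mathbb E$ be the resulting expectation in $(\xi,\zeta)$. For any form $e$,
\[
\cos e(\theta)+\cos e(\theta')=2\cos e(\xi)\cos e(\zeta),\qquad\cos e(\theta')-\cos e(\theta)=2\sin e(\xi)\sin e(\zeta).
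\]
Expanding the exponential shows that $q(F,G)=\mathbb E[(B(\theta')-B(\theta))F(\xi)G(\zeta)]$ is a positive semidefinite symmetric form on real functions. We have $q(\sin a,\sin a)=\Delta(a)$. Moreover
\[
2\sin\big((a+b)(\xi)\big)\sin\big((a-b)(\zeta)\big)=\cos(a(\theta')+b(\theta))-\cos(a(\theta)+b(\theta')).
\]
Using the symmetries $\theta\leftrightarrow\theta'$ and $\theta'\mapsto-\theta'$, we get
\begin{align*}
q(\sin(a+b),\sin(a-b))&=\mathbb E[(B(\theta)-B(\theta'))\cos a(\theta)\cos b(\theta')]\\
&=f(b)\Delta(a)-f(a)\Delta(b).
\end{align*}
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{prop}\label{chain}
Let $0=b_0,b_1,\dots,b_p$ be forms with $f(b_i)\ge c>0$, and let $\sigma=\sum_i\Delta(b_i-b_{i-1})^{1/2}$. For every $k\ge1$,
\[
\Delta(b_p)\le C(c,k)\,\sigma^{2(1-2^{-k})}.
\]
The constant does not depend on $p$ or on the ferromagnet.
\end{prop}
\begin{proof}
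Let $\mathcal A_l$ be the set of sums of $2^l$ forms taken from $\{\pm b_i\}$, and let $d_l$ be the maximum of $\Delta$ on $\mathcal A_l$. Lemma \ref{super} gives $f\ge c_l>0$ on $\mathcal A_l$. An element $a\in\mathcal A_l$ can be reached from $0$ inside $\mathcal A_l$ by building its summands one after another. Each step is some $\pm(b_i-b_{i-1})$, and each $i$ is used at most $2^l$ times. The sum of two consecutive points lies in $\mathcal A_{l+1}$. Summing Lemma \ref{cs} for the increments of $\Delta/f$ gives
\[
d_l\le2^lc_l^{-2}\sigma\,d_{l+1}^{1/2}.
\]
Iterate this $k$ times and use $d_k\le1$.
\end{proof}

We next recall the random walk expansion of Brydges, Fr\"ohlich and Spencer \cite{BFS82}. Fix one spin at $(1,0)$. Given numbers $t_u\ge0$ at the other vertices, let $[F]_t$ be the integral of $Z^{-1}F\exp(\sum J_{uv}S_u\cdot S_v)$ when each $S_u$ is uniform on the circle of radius $(1-2t_u)^{1/2}$. We put $[F]_t=0$ if some $t_u>1/2$. For a walk $\omega$ avoiding the fixed vertex, let $J_\omega$ be the product of the couplings of its steps. Let $\nu_\omega$ be the product over $u$ of the measures $t_u^{k_u-1}dt_u/(k_u-1)!$, where $k_u$ is the number of visits to $u$; for $k_u=0$ take the point mass at $0$. If $F$ depends only on the first components of the spins, then
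\begin{equation}\label{bfs}
[S^2_{u_1}\cdots S^2_{u_{2k}}F]_t=\sum_{\text{pairings}}\ \sum_{\omega_1,\dots,\omega_k}\int[F]_{t+t^1+\dots+t^k}\prod_iJ_{\omega_i}\,d\nu_{\omega_i}(t^i),
\end{equation}
where $\omega_i$ joins the $i$-th pair. This is obtained by iterating the divergence theorem on a disc: the average of $S^2\Phi$ over the circle with parameter $t$ is the integral over $t'\ge0$ of the average of $\partial\Phi/\partial S^2$ over the circle with parameter $t+t'$.

\subsection*{Path measures}
For $1/\delta\in\mathbb N$ consider the ferromagnet whose sites are the points $z=(x,t)$ of $\Lambda\times\delta\Z$ in some time interval. It has \emph{temporal} couplings $\beta I_x/\delta$ between $(x,t)$ and $(x,t+\delta)$, and \emph{spatial} couplings $\beta\delta J_{xy}$ between $(x,t)$ and $(y,t)$. For fixed $L$ and $\delta\to0$, it converges weakly on path space to the Feynman--Kac measure of $H$. Indeed, the free walks and their bridges converge to Brownian ones, and the interaction is bounded and continuous. Unless we say that $\delta>0$, we work with the limit. Inequalities between correlation functions carry over to it.

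Let $T=nV$, where the integer $n$ is fixed in Section \ref{s3}. We need three measures.
\begin{itemize}
\item The \emph{stationary} measure is the ground state process. It is the limit of long intervals with free ends.
\item The \emph{periodic} measure has period $T$ and corresponds to the trace of $e^{-nA}$.
\item The \emph{wired} measure lives on $[0,T]$. All angles at time $0$ are identified to one free angle $X$, and all angles at time $T$ to one free angle $Y$.
\end{itemize}
Put $N=T/L$. For $0\le j<N$ let $W_j=\Lambda\times[jL,(j+1)L)$, and let $m_j$ be the average of $e^{i\theta_z}$ over $W_j$. We add ghost angles $g_j$ and the weight
\[
\exp\Big(\sum_j\kappa_j\re(e^{-ig_j}m_j)\Big),\qquad\kappa_j\ge0.
\]
For $\delta>0$ the result is again a ferromagnet. We write $f_{\beta,\kappa}$ when the parameters matter. Integrating out $g_j$ produces the factor $\cI(\kappa_j|m_j|)$, where $\cI(s)=\frac1{2\pi}\int_\T e^{s\cos g}dg$.

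\begin{lemma}\label{cayley}
If $\beta_0>\beta_*$, then \eqref{lro} holds for even $L$, with one $q$ for all coefficients \eqref{coef}.
\end{lemma}
\begin{proof}
By (G) it suffices to treat \eqref{nn}, and $\mu\ge c$ there. At least $\mu^2V/2$ points $x$ satisfy $f(\theta_x-\theta_0)\ge\mu^2/2$. Neighbours have correlation at least a constant, by comparison with two rotors during a unit time. The Cayley graph generated by these points and the unit vectors is connected and has degree at least $cV$, so its diameter is bounded. Now apply Lemma \ref{super}.
\end{proof}

\subsection*{Notation}
From now on the hypotheses of Theorem \ref{main2} are in force and $\beta\in[\beta_0,\beta_1+1]$. By (G), \eqref{lro} holds for all these $\beta$. Constants $c,C>0$ may depend on $d,R,q,\beta_0,\beta_1$ and on fixed exponents, and $L$ is large. We write $U\lt U'$ if for every $\eta>0$ one has $U\le C_\eta V^\eta U'$. For $\delta>0$ this is required once $\delta$ is small in terms of $L$ and $\eta$. Proposition \ref{chain} then reads
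\begin{equation}\label{chain2}
\Delta(b_p)\lt\sigma^2+V^{-10}.
\end{equation}

\section{Some a priori estimates}\label{s3}

The gradient form of $A$ is
\[
\Gamma(F)=\frac V{2\beta}\sum_x\frac1{I_x}\Big|\frac{\partial F}{\partial\theta_x}\Big|^2,\qquad\av{F\Psi,AF\Psi}=\int\Gamma(F)\Psi^2 .
\]
Clearly $\Gamma(m)\le1/(2\beta)$ and $\Gamma(F)\ge|QF|^2/(2\beta R)$. Using $m\Psi$ as a trial state, we find
\begin{equation}\label{charge}
A\ge\frac{Q^2}{2\beta R},\qquad\frac1{2\beta R}\le\la_1\le\frac1{2\beta\mu^2}.
\end{equation}
Let $F$ be $\re m$ or $\im m$, let $u\in\mathbb R$, and let $H'$ be $H$ plus a bounded real potential. The real part of $e^{-uF}H'e^{uF}$ is $H'-u^2\Gamma(F)/V$. This gives Davies' estimate \cite{Da87}
\begin{equation}\label{davies}
\|e^{-uF}e^{-tH'}e^{uF}\|\le e^{u^2t/(2\beta V)}\|e^{-tH'}\|.
\end{equation}

Our first goal is to control all low-lying states by four matrix elements. Let $D_\ph$ be the point mass at the configuration with all angles equal to $\ph$, and write $D_\pm=D_{\pm\pi/4}$. We consider operators
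\[
K=e^{-\tau A}e^{h\re m}e^{-\tau'A},\qquad\tau,\tau'>0,\quad h\ge0 .
\]
They have positive continuous kernels. Put $K(\ph,\ph')=\av{D_\ph,KD_{\ph'}}$ and
\[
\crr(K)=\log\frac{\av{D_+,KD_+}\av{D_-,KD_-}}{\av{D_+,KD_-}\av{D_-,KD_+}}.
\]

\begin{lemma}\label{mw}
We have
\[
\exp\Big(-\frac{\beta R}2\Big(\frac{\ph^2}\tau+\frac{\ph'^2}{\tau'}\Big)\Big)K(0,0)\le K(\ph,\ph')\le K(0,0).
\]
In particular $\crr(e^{-\tau A})\le\pi^2\beta R/(4\tau)$.
\end{lemma}
\begin{proof}
The upper bound holds because $K$ has nonnegative entries in the Fourier basis. For the lower bound, lift the paths contributing to $K(0,0)$ to $\mathbb R^\Lambda$. Add to every coordinate the piecewise linear function $u$ with values $\ph,0,\ph'$ at the times $0,\tau V,(\tau+\tau')V$. The interaction and the factor $e^{h\re m}$ do not change. By the Cameron--Martin formula the weight is multiplied by
\[
\exp\Big(-\frac\beta2\sum_xI_x\int\dot u^2\,dt-\beta\sum_xI_x\int\dot u\,d\theta_x\Big).
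\]
The last term is odd under $\theta\mapsto-\theta$, so Jensen's inequality gives the bound. For the final assertion write $e^{-\tau A}=e^{-\tau A/2}e^{-\tau A/2}$.
\end{proof}

Consider the positive functions on $\T^\Lambda$ obtained by attaching further rotors, ferromagnetic couplings, and fields with directions in $[-\pi/4,\pi/4]$, and integrating out the new rotors. We call these functions, their positive multiples and the nonzero weak limits of such multiples \emph{admissible}. Examples are $1$, $\Psi$, and $e^{-sA}D_\ph$ for $s\ge0$ and $|\ph|\le\pi/4$.

\begin{lemma}\label{cross}
For admissible $b_1,b_2,b_1',b_2'$,
\[
\av{b_1,Kb_1'}\av{b_2,Kb_2'}\le e^{2\crr(K)}\av{b_1,Kb_2'}\av{b_2,Kb_1'}.
\]
The same holds for $K\otimes K$ on two copies of $\Lambda$, with $e^{4\crr(K)}$.
\end{lemma}
\begin{proof}
By continuity we may assume that only finitely many rotors are attached. Let $\Sigma_\pm=\sum_x\cos(\theta_x\mp\pi/4)$. Put $b^u=be^{u\Sigma_+}$ for $u\ge0$ and $b^u=be^{-u\Sigma_-}$ for $u\le0$. After normalization, $b^u\to D_\pm$ as $u\to\pm\infty$. By (T) in the frame with axes $\pm\pi/4$,
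\[
\partial_u\partial_{v}\log\av{b^u,Kb'^{\,v}}\ge0 .
\]
The integral of this function over the plane is $\crr(K)$. Its integral over $u,v\le0$ is
\[
\ell(b,b')=\log\frac{\av{b,Kb'}\av{D_-,KD_-}}{\av{b,KD_-}\av{D_-,Kb'}},
\]
which therefore lies in $[0,\crr(K)]$. Hence
\[
\ell(b_1,b_1')+\ell(b_2,b_2')-\ell(b_1,b_2')-\ell(b_2,b_1')\le2\crr(K),
\]
and this is the assertion. For $K\otimes K$ the total integral is $2\crr(K)$.
\end{proof}

We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm and $\Psi(0)$ for the value of $\Psi$ at a constant configuration.

\begin{cor}\label{trace}
The following hold.
\begin{enumerate}
\item[(i)] If $\tau=\tau'$, then $\|K\|_2^2\le e^{4\crr(K)}\|K\|^2$.
\item[(ii)] $\crr(e^{-sA}Ke^{-s'A})\le2\crr(K)$ for $s,s'\ge0$.
\item[(iii)] $\Tr e^{-\tau A}\le e^{2\pi^2\beta R/\tau}$ and $\|e^{-\tau A}D_\ph\|^2\le e^{\pi^2\beta R/(4\tau)}\Psi(0)^2$.
\end{enumerate}
\end{cor}
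\begin{proof}
On two copies of $\Lambda$, the uniform measure on the diagonal is admissible, as a limit of multiples of $\exp(J\sum_x\cos(\theta_x-\theta_x'))$. Take it for $b_1=b_1'$, and take $b_2=b_2'=1$. This gives $\|K\|_2^2\av{1,K1}^2\le e^{4\crr(K)}\|K1\|^4$. Since $K\ge0$, we have $\|K1\|^2\le\|K\|\av{1,K1}$, and (i) follows. For (ii) use $e^{-sA}D_\pm$ and $e^{-s'A}D_\pm$. The first bound in (iii) is (i) for $K=e^{-\tau A/2}$, together with Lemma \ref{mw}. For the second take $K=e^{-2\tau A}$, $b_1=b_1'=D_0$, $b_2=b_2'=\Psi$, and use rotation invariance.
\end{proof}

We now fix $n$, independently of $L$ and $\beta$, so that $\Tr e^{-nA}\le1+q/4$.

\begin{lemma}\label{incr}
Without ghosts, $\av{|m(t)-m(s)|^4}\le C(|t-s|/V)^2$. This holds for all $s,t$ in the stationary measure, for $|t-s|\le T/2$ in the periodic measure, and for $s,t\in[T/5,4T/5]$ in the wired measure.
\end{lemma}
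\begin{proof}
By \eqref{davies} and Corollary \ref{trace}(iii), $\av{e^{u(F(t)-F(s))}}\le Ce^{u^2|t-s|/(2\beta V)}$ for $F=\re m,\im m$ and all real $u$. In the wired case we use that the normalization $\av{\bar D,e^{-nA}\bar D}$, where $\bar D$ is the average of the $D_\ph$, is at least $\av{\bar D,\Psi}^2=\Psi(0)^2$.
\end{proof}

\begin{lemma}\label{lower}
There is a constant $r>0$ for which the following hold in all three measures, for arbitrary $\kappa_i\ge0$. In the wired and periodic cases they also hold for small $\delta>0$.
\begin{enumerate}
\item[(i)] $f(\theta_z-\theta_{z'})\ge c$ for all sites $z,z'$ whose times differ by at most $T$.
\item[(ii)] As a function of $\kappa_j$, the partition function satisfies $Z(\kappa_j)\ge ce^{c\kappa_j}Z(0)$.
\item[(iii)] $\mathbb P(|m_j|\le r)\le Ce^{-c\kappa_j}$ and $\av{|e^{ig_j}-m_j/|m_j||^2}\le C/\kappa_j$.
\item[(iv)] If $\kappa_j\ge1$, then $f(\theta_z-g_j)\ge c$ for all sites $z$ with time in $[0,T]$.
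\end{enumerate}
\end{lemma}
\begin{proof}
For (i) we may take $\beta=\beta_0$ and remove the ghosts. The wired measure dominates the stationary one: identify the slices $0$ and $T$ of a long interval, after which the exterior factors out. In the other two measures equal-time correlations are at least $q/2$, by \eqref{lro} and the choice of $n$. For $v=|t-s|/V\le n$, the spectral expansion of $\av{\bar m(t)m(s)}$ has nonnegative terms. By Jensen's inequality it is at least
\[
\tfrac12\av{m\Psi,e^{-vA}m\Psi}\ge\tfrac12\mu^2e^{-v/(2\beta\mu^2)}\ge c .
\]
So some pair of sites at the times $s,t$ has correlation at least $c$, and Lemma \ref{super} gives (i). For fixed $L$, the convergence as $\delta\to0$ is uniform in $z,z'$, so (i) persists for small $\delta$.

By (i), at $\kappa_j=0$ we have $\av{|m_j|^2}\ge c$. Hence $|m_j|\ge2r$ with probability at least $c$, for a suitable $r$. Now reweight by $\cI(\kappa_j|m_j|)$. Since $\cI(2r\kappa)\ge ce^{3r\kappa/2}$ and $\cI(r\kappa)\le e^{r\kappa}$, we get (ii) and the first part of (iii). Given the spins, $g_j$ has density proportional to $\exp(\kappa_j|m_j|\cos(g_j-\arg m_j))$, which gives the second part. Finally, at $\kappa_j=1$ the average of $f(\theta_z-g_j)$ over $W_j$ is at least $c\av{|m_j|^2}$. Thus (iv) follows from (G), (i) and Lemma \ref{super}.
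\end{proof}

\section{Weak ghosts versus an increase of the coupling}\label{s4}

Fix $\alpha<\alpha_1<\alpha_2<(d-2)/2$ and set
\[
\eps=L^{-\alpha_1},\qquad\bk=L^{d-1-\alpha_2}.
\]
In this section the measure is wired or periodic, and $a$ is a form not involving the ghosts.

\begin{lemma}\label{bessel}
For small $\delta>0$, we have $\partial_{\kappa_j}f(a)\lt\Cov(\cos a,|m_j|^2)+V^{-10}$.
\end{lemma}
\begin{proof}
Regard $Z$ and $u=f(a)$ as functions of $\kappa=\kappa_j>0$, and put $p=Z^2u'$. The Bessel equation $\cI''(s)+\cI'(s)/s=\cI(s)$, applied under the integrals defining $Z$ and $uZ$, gives
\begin{equation}\label{ode}
p'+p/\kappa=Z^2\Cov(\cos a,|m_j|^2).
\end{equation}
Write $p$ as an integral over two copies. By (G) its Taylor coefficients are nonnegative. So $p'\ge0$, and $\log p$ is a convex function of $\log\kappa$.

We may assume that $u'(\kappa)\ge V^{-10}$. Since $u'\le1$ and $\log Z$ is convex, $p(\kappa/2)\le Z(\kappa/2)^2\le Z(0)Z(\kappa)$. By Lemma \ref{lower}(ii),
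\[
(\log2)\frac{\kappa p'(\kappa)}{p(\kappa)}\ge\log\frac{p(\kappa)}{p(\kappa/2)}\ge\log\frac{Z(\kappa)}{Z(0)}-10\log V\ge c\kappa-C\log V.
\]
Therefore $p'/p+1/\kappa\ge c/\log V$ for every such $\kappa$. Insert this in \eqref{ode}.
\end{proof}

\begin{prop}\label{sandwich}
Let $\beta\in[\beta_0,\beta_1]$ and $0\le\kappa_j\le2\bk$ for all $j$. For large $L$, independently of $a$,
\[
f_{\beta,0}(a)\le f_{\beta,\kappa}(a)\le f_{\beta+\eps,0}(a)+\eps .
\]
\end{prop}
\begin{proof}
The first inequality is (G). For the second we may take $\delta>0$ and all $\kappa_j$ equal to one parameter $\kappa$. We apply Proposition \ref{chain} with $B=\cos a$. For an edge $e=\{z,z'\}$ write $\Delta(e)=\Delta(\theta_z-\theta_{z'})$, and put
\[
\mathcal D_j=\frac1\delta\sum_{\text{temporal }e\subset W_j}\Delta(e)+\delta\sum_{\text{spatial nearest neighbour }e\subset W_j}\Delta(e).
\]
By \eqref{coef} and (G), $\sum_j\mathcal D_j\le\partial_\beta f(a)$.

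Join $z,z'\in W_j$ by a temporal segment followed by $d$ segments in the coordinate directions. By Lemma \ref{lower}(i), \eqref{chain2} and the Cauchy--Schwarz inequality,
\[
\Delta(\theta_z-\theta_{z'})\lt\frac L\delta\sum_{\text{temporal steps}}\Delta(e)+L\sum_{\text{spatial steps}}\Delta(e)+V^{-10}.
\]
Now average over $z$ and $z'$. The temporal segment lies on a line which is uniformly distributed among $V$ lines. Each spatial segment lies on a line which is uniformly distributed among $(V/L)(L/\delta)$ lines. Hence
\[
\Cov(\cos a,|m_j|^2)\lt\frac LV\mathcal D_j+V^{-10}.
\]
We sum over $j$ and use Lemma \ref{bessel}. Since $L/V=L^{1-d}$ and $\eps/\bk=L^{1-d+\alpha_2-\alpha_1}$, we obtain for large $L$
\[
\partial_\kappa f(a)\le\frac{\eps}{2\bk}\big(\partial_\beta f(a)+1\big).
\]
Integrate along the segment from $(\beta,2\bk)$ to $(\beta+\eps,0)$ and let $\delta\to0$.
\end{proof}

\section{Ghosts separate the past from the future}\label{s5}

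In this section we use the wired measure with all $\kappa_j$ equal to $\kappa\in[\bk,2\bk]$. Let $\cJ=\{j:N/4\le j\le3N/4\}$. For $j\in\cJ$ we measure the dependence between the two ends by
\[
G_j=\av{\sin(X-g_j)\sin(Y-g_j)}=\tfrac12\big(f(X-Y)-f(X+Y-2g_j)\big).
\]
Let $\delta>0$, and fix $g_j=0$ by rotation invariance. Define a positive measure $\bM$ on triples $(\omega,t,S)$ by
\[
\int F\,d\bM=\sum_{\omega:X\to Y}J_\omega\int[F]_t\,d\nu_\omega(t).
\]
If $F$ depends only on the first components of the spins, \eqref{bfs} gives
\begin{equation}\label{mass}
\int F\,d\bM=\av{S^2_XS^2_YF}.
\end{equation}
In particular $\bM$ has total mass $G_j\ge0$. The quotient $\sin M\ph/\sin\ph$ is a polynomial in $\cos\ph$ bounded by $|M|$. Hence, also in the limit $\delta\to0$,
\begin{equation}\label{harm}
|\av{\sin M(X-g_j)\,\sin M'(Y-g_j)}|\le|MM'|\,G_j .
\end{equation}

\begin{lemma}\label{key}
For $j\in\cJ$ and small $\delta>0$,
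\[
G_j\lt V\,\partial_{\kappa_j}f(X+Y-2g_j)+V^{-1}.
\]
\end{lemma}
\begin{proof}
Shortening spins amounts to lowering couplings. So (G) gives
\[
[S^1_z]_t\le(1-2t_z)^{1/2}\av{S^1_z}[1]_t\le(1-t_z)\av{S^1_z}[1]_t .
\]
By \eqref{mass} and Lemma \ref{lower}(iv), $-\Cov(S^2_XS^2_Y,S^1_z)\ge c\int t_z\,d\bM$ for $z\in W_j$. Since $\partial_{\kappa_j}f(X-Y)\ge0$, it follows that
\begin{equation}\label{loc}
\partial_{\kappa_j}f(X+Y-2g_j)\ge-2\partial_{\kappa_j}G_j\ge\frac{c\,\delta}{VL}\sum_{z\in W_j}\int t_z\,d\bM .
\end{equation}
Put $y_z=1-(S^1_z)^2$. We claim that
\begin{equation}\label{third}
\int t_z\,d\bM=\frac13\int y_z1_{\{z\in\omega\}}\,d\bM .
\end{equation}
Fix the parts of $\omega$ before the first and after the last visit to $z$, together with their times $t$. Then $t_z=0$, so $(S^2_z)^2=y_z$ under $[\,\cdot\,]_t$. It remains to sum over a walk from $z$ to $z$. On the right, \eqref{bfs} turns this sum into $\frac13[(S^2_z)^2y_z]_t$. On the left, multiplying $\nu$ by the time at $z$ splits the walk, at any of its visits to $z$, into two walks from $z$ to $z$. Four points have three pairings, so \eqref{bfs} gives $\frac13[(S^2_z)^4]_t$. The two expressions agree.

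We now show that the walk meets many sites where $y_z$ is not too small. Fix $0<\eta<1$ and an integer $k\ge5/\eta$. Let $\rho\in[V^{-\eta},2V^{-\eta}]$ be a multiple of $\delta$. Choose at least $L/(2\rho)$ disjoint slabs in $W_j$, each made of $\rho/\delta$ consecutive time slices. There are at most $V^3$ pairs consisting of a slab and a point of $\Lambda$. We discard two events.

The first is that, in some slab, $\omega$ uses $k$ spatial edges $\{u_i,v_i\}$ whose projections form a tree with $k$ edges in $\Lambda$. Cut $\omega$ at the first use of each of these edges. By \eqref{bfs}, for given edges the $\bM$-measure is at most the product of their couplings times
\[
\Big\langle S^2_XS^2_Y\prod_iS^2_{u_i}S^2_{v_i}\Big\rangle\le1 .
\]
Summing over times and trees bounds the measure of this event by $V^3k!\,(\beta R\rho)^k$.

The second is that, for some slab and some $x$, we have $y_{(x,s)}\le\rho^4$ for at least a fraction $1/(2k)$ of the times $s$ in the slab. By \eqref{mass}, its $\bM$-measure is at most its probability in the ferromagnet, where $y_z=\sin^2\theta_z$. Condition on everything except the path of $\theta_x$ within time distance one of the slab. The potential acting on this path is bounded. So on the slab its law has bounded density with respect to the stationary free walk, which converges to Brownian motion on $\T$ as $\delta\to0$. For Brownian motion, from any starting point, the expected time spent in $\{|\sin\theta|\le\rho^2\}$ during a unit interval is at most $C\rho^2$. By the Markov property its $k$-th moment is at most $k!\,(C\rho^2)^k$. For small $\delta$ the second event therefore has measure at most $C_kV^3\rho^k$.

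Together the two events have measure at most $V^{-1}$ for large $L$. Suppose that neither occurs. The walk avoids $g_j$, and no other ghost is attached to $W_j$. So for every slab, some piece of $\omega$ stays in the slab and meets all its slices. This piece projects to at most $k$ points of $\Lambda$, and one of them is visited in at least a fraction $1/k$ of the slices. Consequently
\[
\delta\sum_{z\in W_j}y_z1_{\{z\in\omega\}}\ge\frac L{2\rho}\cdot\frac{\rho}{2k}\cdot\rho^4 .
\]
With \eqref{loc} and \eqref{third} we obtain $\partial_{\kappa_j}f(X+Y-2g_j)\ge c_k\rho^4V^{-1}(G_j-V^{-1})$. Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

The form on the right of Lemma \ref{key} depends on $j$, so the derivatives cannot yet be added up. To change the form we need to know that neighbouring ghosts are close.

\begin{lemma}\label{adjacent}
For $0\le j<N-1$ we have $1-f(g_j-g_{j+1})\le C/\bk$.
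\end{lemma}
\begin{proof}
As in Lemma \ref{lower}, it suffices to consider the limit of long free intervals with a ghost in every window. This limit is stationary under shifts by $L$, with transfer operator
\[
\mathcal T=\frac1{2\pi}\int_\T e^{-LH_g}dg=\sum_MP_Me^{-LH_0}P_M,\qquad H_g=H-\frac\kappa L\re(e^{-ig}m).
\]
Here $P_M$ is the projection onto $Q=M$. Let $\Omega$ be the ground state of $H_0$. Its energy is at most $0$ and the potential is $O(V)$, so its kinetic energy is $O(V)$. Thus $\|Q\Omega\|\le CV$, and $\|P_M\Omega\|^2\ge c/V$ for some $M$. It follows that $\|\mathcal T\|\ge cV^{-1}\|e^{-LH_0}\|$.

By \eqref{davies}, for $s,t$ in the closure of one window and $F=\re m,\im m$,
\[
\av{e^{u(F(t)-F(s))}}\le CVe^{u^2L/(2\beta V)}\qquad(u\in\mathbb R).
\]
Hence $\av{|m_j-m_{j+1}|^2}\le CL(\log V)/V\le C/\bk$. Now apply Lemma \ref{lower}(iii).
\end{proof}

\begin{prop}\label{decouple}
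Uniformly in $\beta\in[\beta_0,\beta_1]$,
\[
\frac1{\bk N}\int_{\bk}^{2\bk}\sum_{j\in\cJ}G_j\,d\kappa\lt\frac V{\bk^2}=L^{2-d+2\alpha_2}.
\]
In particular the left side tends to zero.
\end{prop}
\begin{proof}
First let $\delta>0$. For a dyadic interval $P=[i,i']=[2^kl,2^k(l+1)]\subset[0,N-1]$ put $a_P=2(g_i-g_{i'})$. Also put $a_0=X+Y-2g_0$. The binary expansion of $j$ writes $X+Y-2g_j$ as $a_0$ plus $O(\log N)$ forms $a_P$. The partial sums have the form $X+Y-2g_i$, and $f\ge c$ on them by Lemmas \ref{lower}(iv) and \ref{super}. We apply \eqref{chain2} with $B=\re(e^{-ig_j}m_j)$, for which $\Delta=\partial_{\kappa_j}f$. This gives
\[
\partial_{\kappa_j}f(X+Y-2g_j)\lt\partial_{\kappa_j}\Big(f(a_0)+\sum_Pf(a_P)\Big)+V^{-10},
\]
where by positivity the sum may run over all $P$. Now sum over $j$, integrate in $\kappa$, use Lemma \ref{key}, and let $\delta\to0$. We find
\[
\int_{\bk}^{2\bk}\sum_{j\in\cJ}G_j\,d\kappa\lt V\Big(1+\sum_P\big(1-f_{\beta,\bk}(a_P)\big)\Big)+\frac{\bk N}V .
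\]
By Lemmas \ref{super} and \ref{adjacent}, $1-f(a_P)\le4(1-f(g_i-g_{i'}))\le C|P|/\bk$. The sum over $P$ is therefore at most $CN(\log N)/\bk$. Since $\bk\le\min(N,V)$, the assertion follows.
\end{proof}

\section{Quantum rotors converge to the rigid rotor}\label{s6}

\subsection{The exceptional couplings}
Choose weights $w_\nu>0$ with sum one, indexed by $\nu=(M,M',p,p')\in\Z^2\times\Z_{\ge0}^2$. Put
\[
O_{\nu,j}=\re\big(e^{i(MX+M'Y)}m_j^p\,\bar m_j^{p'}\big),\qquad
\Phi_L(\beta)=\frac1{|\cJ|}\sum_{j\in\cJ}\sum_\nu w_\nu\av{O_{\nu,j}}^{\rm wired}_{\beta,0}+\av{|m_0|^2}^{\rm per}_{\beta,0}.
\]
All these observables are averages of cosines of forms without ghosts. So $\Phi_L$ is nondecreasing with values in $[0,2]$, and Proposition \ref{sandwich} applies to each term. Define
\[
B_L=\{\beta\in[\beta_0,\beta_1]:\Phi_L(\beta+\eps)-\Phi_L(\beta)>2\eps L^\alpha\}.
\]
The increment has integral at most $2\eps$, so $|B_L|\le L^{-\alpha}$. Note that $\eps L^\alpha\to0$. For the rest of this section we fix a sequence with $\beta_L\in[\beta_0,\beta_1]\setminus B_L$.

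\begin{lemma}\label{good}
Along this sequence the following hold.
\begin{enumerate}
\item[(i)] $\Tr\big(e^{-nA}(|m|^2-\mu^2)^2\big)\to0$.
\item[(ii)] There are $\tau_L\in[n/4,3n/4]$ with the following property. In every weak limit of the laws of $(X,Y,m(\tau_LV))$ under the wired measure without ghosts, $\Theta=\arg m$ is defined almost surely, and the law of $(X-\Theta,Y-\Theta)$ is invariant under a change of sign of either coordinate.
\end{enumerate}
\end{lemma}
\begin{proof}
In the periodic measure take $\kappa_0=1$ and all other $\kappa_j=0$. By Proposition \ref{sandwich} this changes $\av{|m_0|^2}$ by $o(1)$. That is, $\Cov(|m_0|^2,\cI(|m_0|))\to0$ without ghosts. The function $s\mapsto\cI(\sqrt s)$ has derivative at least $1/4$, so the variance of $|m_0|^2$ tends to zero. By Lemma \ref{incr} the same is true for $|m(0)|^2$. The ground state has weight at least $1/2$ in the thermal state, so the mean is $\mu^2+o(1)$. This proves (i).

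By Propositions \ref{sandwich} and \ref{decouple}, the average over $\kappa\in[\bk,2\bk]$ and $j\in\cJ$ of
\[
G_j+\sum_\nu w_\nu\big(\av{O_{\nu,j}}_{\beta,\kappa}-\av{O_{\nu,j}}_{\beta,0}\big)
\]
tends to zero. Choose $\kappa$ and $j$ for which this quantity tends to zero, and put $\tau_L=jL/V$. All its terms are nonnegative, and all moments are real by the symmetry $\theta\mapsto-\theta$. So $(X,Y,m_j)$ has the same limit laws with and without ghosts. Without ghosts we may replace $m_j$ by $m(\tau_LV)$, by Lemma \ref{incr}. With ghosts, Lemma \ref{lower}(iii) shows that in the limit $|m|\ge r$ and $g_j=\Theta$. By \eqref{harm}, $\sin M(X-\Theta)\sin M'(Y-\Theta)$ has mean zero for all $M,M'$. Products of a sine and a cosine have mean zero by symmetry. This gives the invariance.
\end{proof}

\subsection{The low-energy space}
Let $\cU$ be a free ultrafilter on our sequence. We keep the letters $\beta,\mu,\tau$ for the limits of $\beta_L,\mu,\tau_L$. For each $L$ choose an orthonormal basis of joint eigenvectors of $A$ and $Q$, ordered by energy. In the ultraproduct of the Hilbert spaces, let $\cH$ be the closed span of the classes of the $k$-th basis vectors, for those $k$ whose energies have a finite limit. The operators $A$ and $Q$ act diagonally on $\cH$ and satisfy $A\ge Q^2/(2\beta R)$.

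By Corollary \ref{trace}(iii), the number of eigenvalues below a given $E$ is bounded uniformly in $L$. If $\av{\xi,A\xi}\le C$, the component of $\xi$ above $E$ has squared norm at most $C/E$. Hence every bounded sequence of vectors with bounded energy defines an element of $\cH$. Since $\Gamma(mF)\le2\Gamma(F)+|F|^2/\beta$, multiplication by $m$ and by $\bar m$ preserves such sequences. We thus obtain a normal operator $m$ on $\cH$, and $|m|=\mu$ by Lemma \ref{good}(i).

The unitary $U=m/\mu$ raises the charge by one. Let $\cH_0$ be the subspace of charge zero. The map $\sum_MU^M\xi_M\mapsto\sum_Me^{iM\Theta}\xi_M$ identifies
\[
\cH=L_2(\T;\cH_0),\qquad U=e^{i\Theta},\qquad Q=-i\,d/d\Theta ,
\]
where $d\Theta$ is normalized. Because $A\ge Q^2/(2\beta R)$, for $s>0$ the series
\[
B_s(\Theta)=\sum_Me^{iM\Theta}U^{-M}P_Me^{-sA}:\cH\to\cH_0
\]
converges in norm, uniformly in $\Theta$. It evaluates the continuous function $e^{-sA}\xi$ at $\Theta$.

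\begin{prop}\label{one}
The space $\cH_0$ is one-dimensional.
\end{prop}
\begin{proof}
By Corollary \ref{trace}(iii), for $s>0$ the vectors $e^{-sA}D_0/\Psi(0)$ are bounded and have bounded energy. They define a continuous function $v_s=e^{-sA/2}v_{s/2}\in\cH$. Put
\[
k(\ph,\ph')=\av{v_\tau(-\ph),v_{n-\tau}(-\ph')}_{\cH_0}.
\]
Since $D_\ph=e^{-i\ph Q}D_0$, for every continuous $F$ on the unit disc we have
\begin{equation}\label{kernel}
\lim_\cU\frac{\av{D_\ph,e^{-\tau_LA}F(m)e^{-(n-\tau_L)A}D_{\ph'}}}{\Psi(0)^2}=\int_\T F(\mu e^{i\Theta})\,k(\ph-\Theta,\ph'-\Theta)\,d\Theta .
\end{equation}
The functions on the left are equicontinuous in $(\ph,\ph')$ by \eqref{charge}, so the limit is uniform. Thus $k$ has mean at least one and is proportional to the limiting density of $(X-\Theta,Y-\Theta)$. By Lemma \ref{good}(ii), the four values $k(\pm\pi/4,\pm\pi/4)$ coincide.

Let $K_h=e^{-\tau_LA}e^{h\re m}e^{-(n-\tau_L)A}$. The functions $p_h(\Theta)=e^{h\mu\cos\Theta}/\cI(h\mu)$ form an approximate identity as $h\to\infty$. So \eqref{kernel} gives
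\[
\lim_{h\to\infty}\lim_\cU\frac{K_h(\ph,\ph')}{\cI(h\mu)\Psi(0)^2}=k(\ph,\ph').
\]
Lemma \ref{mw} now shows that $c\,k(0,0)\le k\le k(0,0)$, so $k$ is strictly positive. We conclude that $\lim_{h\to\infty}\lim_\cU\crr(K_h)=0$.

For $K_h'=e^{-nA}e^{h\re m}e^{-nA}$, parts (i) and (ii) of Corollary \ref{trace} give
\[
\|K_h'\|_2\le e^{4\crr(K_h)}\|K_h'\|.
\]
This inequality passes to $\cH$. Indeed, the Hilbert--Schmidt norm is lower semicontinuous, and the operator norm converges because of the factors $e^{-nA}$. On $\cH$,
\[
\frac{K_h'}{\cI(h\mu)}=\int_\T p_h(\Theta)B_n(\Theta)^*B_n(\Theta)\,d\Theta\longrightarrow B_n(0)^*B_n(0)
\]
in norm as $h\to\infty$. Hence $\|B_n(0)^*B_n(0)\|_2\le\|B_n(0)^*B_n(0)\|$, and $B_n(0)$ has rank at most one. But its restriction to $\cH_0$ is the injective operator $e^{-nA}$, and $\Psi\in\cH_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
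By Proposition \ref{one}, the subspace of $\cH$ of charge $M$ is spanned by $U^M\Psi$. So along $\cU$ the lowest eigenvalue of charge $M$ has a finite limit, again denoted $\la_M$, and the second tends to infinity. Choose the phase of $\Psi_M$ so that its inner product with $m^M\Psi$, or with $\bar m^{-M}\Psi$ if $M<0$, is nonnegative. Then the class of $\Psi_M$ is $U^M\Psi$, which gives III) along $\cU$.

Let $s>0$. In the stationary measure, $\mu^{-2}\,\bar m(sV)\,m(0)$ converges in law along $\cU$ to a variable $e^{i\gamma_s}$ on the unit circle. For $M\ge0$,
\[
\mathbb E\cos M\gamma_s=\av{U^M\Psi,e^{-sA}U^M\Psi}=e^{-s\la_M}.
\]
By Lemma \ref{incr}, $\mathbb E(1-\cos\gamma_s)^2\le Cs^2$. Since
\[
|1-\cos M\gamma-M^2(1-\cos\gamma)|\le C_M(1-\cos\gamma)^2,
\]
we get $1-e^{-s\la_M}=M^2(1-e^{-s\la_1})+O(s^2)$. Letting $s\to0$ gives $\la_M=M^2\la_1$. Complex conjugation gives $\la_{-M}=\la_M$, so I) holds along $\cU$.

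For any $s>0$, the eigenvalues above $E$ contribute at most $e^{-sE/2}\Tr e^{-sA/2}$ to $\Tr e^{-sA}$. By Corollary \ref{trace}(iii) the traces therefore converge to the trace on $\cH$, which is II). The ultrafilter was arbitrary, so Theorem \ref{main2} follows. Theorem \ref{main} is a special case by Lemma \ref{cayley}.
\end{proof}

\section{Application to small symmetry breaking fields}\label{s7}

The tower is expected to respond to an external field of size $V^{-2}$ like a pendulum; this is the $\delta$-regime of Leutwyler \cite{Le87}. The prediction follows from what we have proved.

\begin{theorem}\label{pendulum}
Consider a sequence as in Theorem \ref{main} or \ref{main2}, and fix $h\in\mathbb R$ and $k\ge1$. The difference between the $k$-th eigenvalues of
\[
V\Big(H-\frac h{V^2}\sum_x\cos\theta_x-E_0\Big)\qquad\text{and}\qquad-\la_1\frac{d^2}{d\Theta^2}-h\mu\cos\Theta\ \text{ on }L_2(\T)
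\]
tends to zero.
\end{theorem}
\begin{proof}
The first operator is $A_h=A-h\re m$. Let $P$ be the projection onto the span of the $\Psi_M$ with $|M|\le M_0$. By I), II) and \eqref{charge}, $A\ge M_0^2/(2\beta R)$ on the range of $1-P$ for large $L$. For $s>0$ we then have
\[
A_h\ge P(A_h-s)P+\Big(\frac{M_0^2}{2\beta R}-|h|-\frac{h^2}s\Big)(1-P).
\]
By the min-max principle, once $M_0$ is large the $k$-th eigenvalue of $A_h$ is within $s$ of that of its compression to the range of $P$. The same argument applies to the pendulum and the functions $e^{iM\Theta}$. By I) and III), the two compressed matrices differ by $o(1)$.
\end{proof}

\begin{rem}
In dimension two the bounds $\kappa\ll V/L$ of Section \ref{s4} and $\kappa\gg\sqrt V$ of Section \ref{s5} just fail to overlap. A gain of any small power in either of them would be enough. Note also that the moment of inertia $V/(2\la_1)$ in our theorems is that of the finite system. We have not shown that $\la_1$ converges, and it remains to identify $1/(2\la_1)$ with the thermodynamic compressibility.
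\end{rem}

\end{document}
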